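# Generic Weight-Monodromy via Artin vanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove one half of the weight-monodromy conjecture for the middle compactly supported cohomology of every smooth affine variety over a $p$-adic field. This gives a weak Lefschetz theorem for the conjecture: its failure on a smooth projective variety is bounded by the Betti numbers of any smooth ample divisor. In particular, for a smooth variety finite over an abelian variety, the conjecture holds for almost all twists by torsion characters. For the vanishing cohomology of any smooth ample divisor, it holds up to an error of one in the weights. Finally, removing this error is shown to be equivalent to the full conjecture, which we do not prove.

## 1. Introduction

Let $K/\mathbb Q_p$ be a finite extension, $\ell\ne p$ a prime, and $X$ a smooth projective variety over $\bar K$. An open subgroup of $\mathrm{Gal}(\bar K/K)$ acts on $H^i(X)=H^i(X,\bar{\mathbb Q}_\ell)$. Frobenius weights define a filtration $W_\bullet$ on this space, and the monodromy operator $N$ acts on $\mathrm{gr}^W H^i(X)$ with degree $-2$. Thus $\mathrm{gr}^WH^i(X)$ is a direct sum of *strings*
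$$S(w,r)=\langle x,Nx,\dots,N^{r-1}x\rangle,\qquad \deg x=w+r-1,\quad N^rx=0 .$$
We call $w$ the *centre* and $r$ the *length*. The strings that occur are well defined, with their multiplicities.

Deligne's weight-monodromy conjecture [Del71] says that $N^a:\mathrm{gr}^W_{i+a}\to\mathrm{gr}^W_{i-a}$ is bijective for all $a\geq 0$. Equivalently, every string in $H^i(X)$ has centre $i$. We measure its failure by the *impure dimension*
$$\mathrm{imp}(X):=\sum_i\big(\text{total length of the strings in }H^i(X)\text{ of centre}\ne i\big).\tag{1.1}$$
This is at most the total Betti number $b(X)$, and the conjecture predicts that it is zero. Our arithmetic input is the following theorem.

**Theorem 1.0.1** (Scholze) [Sch12, Theorem 9.6]. *The weight-monodromy conjecture holds for a smooth connected projective variety that is a set-theoretic complete intersection in a smooth projective toric variety.*

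Scholze approximates the equations under tilting and applies Deligne's theorem in equal characteristic. The complete intersection hypothesis ensures that the approximating variety has the right dimension.

### 1.1. Artin vanishing at a special point

Our aim is to extract from Theorem 1.0.1 statements about varieties with no restriction on their equations or their reduction.

Rai and Shuddhodan [RS23] study a Radon transform whose stalks, for projective $X$, are the complexes $R\Gamma_c(X\setminus D)$, where $D$ runs over the hyperplane sections. Artin vanishing makes this transform left $t$-exact. Reading this at a generic hyperplane, they obtain weak Lefschetz theorems and divisibility bounds for Frobenius eigenvalues over finite fields.

We read the same exactness at a *special* point of the parameter space. There it says that the lowest cohomology of a special stalk injects into that of the generic stalk. Over a $p$-adic field, the generic point can be replaced by a nearby closed point without losing the Galois action. We then show that, after passing to a suitable fibre bundle, every smooth affine variety is a special member of a family covered by Theorem 1.0.1.

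**1.1.1. Earlier work.** In mixed characteristic the conjecture is known in dimension at most two [RZ82], [dJ96]. It is also known for $p$-adically uniformized varieties [Ito05], for complete intersections in abelian varieties [Wea23], and for semistable varieties whose log special fibre lifts projectively to characteristic zero [Nak26]. Hansen and Zavyalov [HZ23] prove a local version, for nearby cycles on a cofinal family of models. Esnault and Kerz [EK23] reduce the conjecture to a problem about Lefschetz pencils.

Several of our tools have precedents.

- Deformation to hypersurfaces was used to reprove the Weil conjectures by Scholl [Sch11] and, with affine hypersurfaces and Artin vanishing, by Zhang [Zha26].
- Lemma 3.2.1 is a standard consequence of Artin vanishing. Degeneration arguments of this kind give the Betti bounds of [WZ25].
- Lemma 3.2.2 is a variant, at a singular point of a sheaf, of Kisin's local constancy theorem [Kis99].
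- Growth estimates for Betti numbers in abelian towers, like the one used in §6, appear in [DCL19] and [RCS26].

**1.1.2. Conventions.** Varieties are separated, of finite type over $\bar K$, and equidimensional. They need not be connected. Cohomology has coefficients in $\bar{\mathbb Q}_\ell$.

A *Galois module* is a finite-dimensional continuous $\bar{\mathbb Q}_\ell$-representation of some open subgroup of $\mathrm{Gal}(\bar K/K)$. A morphism is a linear map equivariant for some open subgroup. We may therefore enlarge $K$ freely. Frobenius eigenvalues on the cohomology of a variety are Weil numbers ([RZ82], [dJ96]; see [Och99]). On modules with this property, $W_\bullet$ is canonical and $\mathrm{gr}^W$ is an exact tensor functor [Del80, §1.7].

We write $M\le w$ if all strings of $M$ have centre at most $w$. We call $M$ *pure of weight $w$* if they all have centre $w$. The Euler characteristic of $X$ is denoted by $e(X)$.

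## 2. Summary of results

### 2.1. Half of the conjecture for affine varieties

The following is proved in §4.

**Theorem 2.1.1.** *Let $U$ be a smooth affine variety of dimension $n$. Then every string in $H^n_c(U)$ has centre at most $n$. In particular, the Frobenius weights on the inertia invariants of $H^n_c(U)$ are at most $n$.*

This is the analogue over $p$-adic fields, in degree $n$, of Deligne's bound on the weights of compactly supported cohomology over finite fields.

### 2.2. A weak Lefschetz theorem for weight-monodromy

Let $X$ be smooth and projective of dimension $n\geq1$, and let $D\subset X$ be a smooth ample divisor. Put
$$H^n(X)_{\rm prim}=\ker\big(H^n(X)\to H^n(D)\big),\qquad H^{n-1}(D)_{\rm van}=\mathrm{coker}\big(H^{n-1}(X)\to H^{n-1}(D)\big).$$

**Theorem 2.2.1.** *For every such pair $(X,D)$ the following hold.*

*(a) The strings $S(w,r)$ of $H^n(X)_{\rm prim}$ satisfy*
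$$\sum r\,|w-n|\le 2\dim H^{n-1}(D)_{\rm van}.$$

*(b) $\mathrm{imp}(X)\le 2\,b(D)$.*

*(c) Every string of $H^{n-1}(D)_{\rm van}$ has centre $n-2$, $n-1$ or $n$.*

The proof is in §5. The error in (c) is one, whatever the dimension.

### 2.3. Applications to generic twists and hypersurface sections

Let $A$ be an abelian variety of dimension $g$. Write $[m]_*\bar{\mathbb Q}_\ell=\bigoplus_\chi\mathcal L_\chi$, where $\chi$ runs over the $m^{2g}$ characters of $A[m]$. For a morphism $a:X\to A$, let $X_m\to X$ be the étale cover obtained by pulling back $[m]$.

**Theorem 2.3.1** (Generic weight-monodromy). *Let $X$ be smooth and projective of dimension $n\ge1$, and let $a:X\to A$ be finite. There is a constant $C$ such that for all $m\ge1$,*
$$\mathrm{imp}(X_m)\le Cm^{2g-2},\qquad \big|\,b_n(X_m)-m^{2g}|e(X)|\,\big|\le Cm^{2g-2}.$$
*For all but at most $Cm^{2g-2}$ of the $m^{2g}$ characters $\chi$ of $A[m]$, the group $H^i(X,a^*\mathcal L_\chi)$ is pure of weight $i$ for every $i$.*

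The constant depends only on $n$ and the Chern numbers of $(X,a^*L)$, for a very ample line bundle $L$ on $A$.

The statement is modelled on generic vanishing [GL87], but its content lies in the degree that does not vanish. Every twist has Euler characteristic $e(X)$, which is nonzero, for example, for every smooth proper subvariety of a simple abelian variety. Moreover, the cohomology of *any* smooth projective variety is a direct summand of that of some $X$ as in the theorem (Remark 6.1.1).

**Theorem 2.3.2.** *Let $X$ be smooth and projective of dimension $n+1\ge2$, and let $L$ be very ample. There is a constant $C$ such that every smooth $Y\in|L^{\otimes d}|$ satisfies $\mathrm{imp}(Y)\le Cd^{n}$.*

Since $b(Y)=c_1(L)^{n+1}d^{n+1}+O(d^n)$, the conjecture holds on a proportion $1-O(1/d)$ of the cohomology of every smooth hypersurface section of degree $d$. Both theorems are proved in §6.

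### 2.4. The error of one is the whole conjecture

In §7 we show that the error in Theorem 2.2.1(c) is all that remains to be removed.

**Theorem 2.4.1.** *The following are equivalent.*

*(a) The weight-monodromy conjecture holds for all smooth projective varieties over $\bar K$.*

*(b) For every smooth projective $X$ and every smooth very ample divisor $D\subset X$, the module $H^{\dim D}(D)_{\rm van}$ is pure of weight $\dim D$.*

### 2.5. Leitfaden

```
Artin vanishing (3.2.1) + p-adic constancy (3.2.2)
                     |
                     v
          Specialization (3.2.3) ---------------------+
                     |                                |
                     | + Scholze (1.0.1)              |
                     v                                v
          Affine varieties (2.1.1) ------->  Equivalence (2.4.1)
                     |
                     v
          Weak Lefschetz (2.2.1)
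              |               |
              v               v
  Generic twists (2.3.1)   Hypersurfaces (2.3.2)
```

## 3. Preliminary results

We need some linear algebra of strings and a way of comparing nearby fibres of an affine family.

### 3.1. Summary of results needed about strings

A *graded $N$-module* is a finite-dimensional graded vector space with an endomorphism $N$ of degree $-2$. Statements about these apply to Galois modules through $\mathrm{gr}^W$. Put
$$\deg M=\sum_a a\dim M_a.$$
This is additive in exact sequences, and $\deg S(w,r)=wr$. A Tate twist $(-1)$ raises centres by $2$. The Clebsch–Gordan rule reads
$$S(w,r)\otimes S(w',r')\simeq\bigoplus_{j=0}^{\min(r,r')-1}S(w+w',\,r+r'-1-2j).\tag{3.1}$$

Call $M$ *self-dual of weight $w$* if $M\simeq M^\vee(-w)$. Its strings are then symmetric under $S(c,r)\mapsto S(2w-c,r)$, and so $\deg M=w\dim M$.

**Lemma 3.1.1.** *One has $M\le w$ if and only if $\deg M'\le w\dim M'$ for every graded $N$-submodule $M'\subset M$. The condition $M\le w$ is stable under submodules and extensions.*

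*Proof.* Consider a nonzero map $S(c,r)\to S(c',r')$. Its image is a string. As a quotient of the source it has centre at least $c$, and as a submodule of the target it has centre at most $c'$. Hence $c\le c'$. It follows that a submodule $M'$ of a module $M\le w$ again satisfies $M'\le w$, so that $\deg M'\le w\dim M'$.

For the converse, take $M'$ to be a string of $M$. Stability under extensions follows from this criterion and the additivity of $\deg$ and $\dim$. ∎

**Lemma 3.1.2.** *Let $0\to V\to E\to H\to0$ be exact. Suppose that $E\le n$, that $V$ is self-dual of weight $n-1$, and that $H$ is self-dual of weight $n$. Then:*

*(a) the strings $S(w,r)$ of $H$ satisfy $\sum r|w-n|\le2\dim V$;*

*(b) the centres of $V$ lie in $\{n-2,n-1,n\}$.*

*Proof.* Decompose $H$ into strings, and let $H^+$ be the sum of those with centre greater than $n$. Applying Lemma 3.1.1 to the preimage of $H^+$ in $E$ gives
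$$\deg H^++(n-1)\dim V\le n(\dim H^++\dim V).$$
That is, $\sum_{w>n}r(w-n)\le\dim V$. Self-duality of $H$ gives the same bound for the strings with $w<n$, which proves (a). For (b), we have $V\le n$ because $V\subset E$, and its centres are symmetric about $n-1$. ∎

### 3.2. A criterion for specialization

Let $S$ be a smooth curve, $i:\{0\}\to S$ the inclusion of a closed point, and $j$ the inclusion of its complement.

**Lemma 3.2.1.** *Let $\pi:\mathcal U\to S$ be smooth and affine of relative dimension $n$, and put $\mathcal F=R^n\pi_!\bar{\mathbb Q}_\ell$. Then $\mathcal F\to j_*j^*\mathcal F$ is injective.*

*Proof.* The complex $\bar{\mathbb Q}_\ell[n+1]$ is perverse on $\mathcal U$, and $R\pi_!$ is left $t$-exact by Artin vanishing [BBDG18, §4.1]. So $i^!R\pi_!\bar{\mathbb Q}_\ell$ lies in degrees at least $n+1$. Artin vanishing on the fibres gives $R^q\pi_!\bar{\mathbb Q}_\ell=0$ for $q<n$. Therefore
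$$H^0(i^!\mathcal F)=H^n(i^!R\pi_!\bar{\mathbb Q}_\ell)=0 .$$
Thus $\mathcal F$ has no section supported at $0$. ∎

**Lemma 3.2.2.** *Let $\mathcal F$ be a constructible $\bar{\mathbb Q}_\ell$-sheaf on a model of $S$ over $K$. Suppose that $\mathcal F$ is lisse away from $0$ and that $\mathcal F\to j_*j^*\mathcal F$ is injective. Then there are a point $t\in S(\bar K)\setminus\{0\}$ and an injection of Galois modules $\mathcal F_0\hookrightarrow\mathcal F_t$.*

*Proof.* The hypothesis says that the specialization map from $\mathcal F_0$ to the geometric generic stalk is injective. This is preserved by each pullback below.

Choose a lattice in $j^*\mathcal F$. Replace $S$ by its normalization in a finite étale cover of $S\setminus\{0\}$ that trivializes the lattice modulo $\ell$, and replace $0$ by a point above it. After enlarging $K$ and shrinking $S$, we may assume that:

- the arithmetic monodromy group of $j^*\mathcal F$ is a pro-$\ell$ group;
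- $S$ is affine, and $0$ is a rational point cut out by a local parameter $u\in\mathcal O(S)$.

Let $\varpi$ be a uniformizer of $K$ and put $R=\mathcal O_K[[x]]$. By the $p$-adic implicit function theorem, each of the finitely many generators of $\mathcal O(S)$ is a power series in $u$ with positive radius of convergence. For $a\gg0$, the substitution $u=\varpi^ax$ therefore defines a $K$-morphism
$$\Delta:=\mathrm{Spec}\,R[1/\varpi]\longrightarrow S .$$
The preimage of $0$ is the point $x=0$. We pull $\mathcal F$ back to $\Delta$. It is lisse on $\Delta^*=\mathrm{Spec}\,R[1/\varpi x]$, with pro-$\ell$ monodromy.

The ring $R$ is a complete regular local ring, and $\varpi x=0$ is a normal crossings divisor. By Abhyankar's lemma [SGA1, XIII, §5], the action on the generic stalk $M$ factors through the Galois group $\Pi$ of the cover obtained by adjoining the unramified extensions of $K$ and all prime-to-$p$ roots of $\varpi$ and of $x$.

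Let $J\subset\Pi$ be the subgroup fixing the unramified extensions and the roots of $\varpi$. It is normal, and it is the inertia group along $x=0$. The quotient $\Pi/J$ is the tame Galois group of $K$. So $M^J$ defines a lisse sheaf $\mathcal G$ on $\Delta$ which is pulled back from $\mathrm{Spec}\,K$. This is a subsheaf of $j_*j^*\mathcal F$, and the two have the same stalk at $x=0$. Taking for $t$ the point $x=\varpi$, we obtain
$$\mathcal F_0\hookrightarrow\mathcal G_0\simeq\mathcal G_t\hookrightarrow\mathcal F_t .\qquad ∎$$

Now let $P$ be a smooth projective variety of dimension $n+c$. Let $f=(f_0,\dots,f_c)$ be a tuple of sections of very ample line bundles $L_0,\dots,L_c$. Consider the schemes
$$Y_f=\{f_1=\dots=f_c=0\},\qquad D_f=Y_f\cap\{f_0=0\},\qquad U_f=Y_f\setminus D_f .$$
Call $f$ *transverse* if $Y_f$ and $D_f$ are smooth of dimensions $n$ and $n-1$.

**Proposition 3.2.3.** *Suppose that $U_f$ is smooth of dimension $n\ge1$. No assumption is made on $Y_f$ along $D_f$.*

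*(a) There are a transverse tuple $f'$ and an injection of Galois modules $H^n_c(U_f)\hookrightarrow H^n_c(U_{f'})$.*

*(b) If $c=0$, there are a transverse $f'$ and an injection of Galois modules*
$$\ker\big(H^n_c(U_f)\to H^n(P)\big)\hookrightarrow H^{n-1}(D_{f'})_{\rm van}.$$

*Proof.* By Bertini's theorem there is a transverse tuple $h$. Put $f(t)=(1-t)f+th$. Transversality is an open condition, so $f(t)$ is transverse for all but finitely many $t$. Let $S\subset\mathbb A^1$ consist of $0$ and the transverse values of $t$.

The varieties $U_{f(t)}$ form a family $\pi:\mathcal U\to S$. It is affine, since it is closed in the nonvanishing locus of a section of a relatively ample line bundle on $P\times S$. It is smooth by the Jacobian criterion, since each fibre is smooth of codimension $c$ and is cut out by $c$ equations.

Shrink $S$ around $0$ so that $\mathcal F=R^n\pi_!\bar{\mathbb Q}_\ell$ is lisse away from $0$. Part (a) follows from Lemmas 3.2.1 and 3.2.2.

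If $c=0$, then $\mathcal U$ is open in $P\times S$, so $\mathcal F$ maps to the geometrically constant sheaf $H^n(P)$. The kernel is a subsheaf of $\mathcal F$ and satisfies the hypotheses of Lemma 3.2.2. Its stalk at $t\ne0$ is $H^{n-1}(D_{f(t)})_{\rm van}$. This gives (b). ∎

## 4. Affine varieties as limits of complete intersections

To apply Proposition 3.2.3 we must present an affine variety as some $U_f$ with $P$ toric. The obstruction is its normal bundle. We remove it by a form of the splitting principle that preserves both affineness and the middle degree.

### 4.1. Splitting the tangent bundle

**Lemma 4.1.1.** *Let $U$ be smooth and affine of dimension $n$, and put $\delta=n(n-1)/2$. There are a smooth affine variety $U'$ of dimension $n+2\delta$, whose tangent bundle is a direct sum of line bundles, and an injection*
$$H^n_c(U)(-\delta)\hookrightarrow H^{n+2\delta}_c(U').$$

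*Proof.* Let $U'\to U$ parametrize decompositions $T_U=A_1\oplus\dots\oplus A_n$ into lines. This map is Zariski locally trivial. Its fibre is the quotient of $\mathrm{GL}_n$ by the diagonal torus, which is affine of dimension $2\delta$. So $U'$ is smooth and affine.

The tangent bundle of $U'$ is an extension of $\bigoplus A_i$ by $\bigoplus_{i\ne j}\mathcal Hom(A_i,A_j)$. The extension splits because $U'$ is affine.

The map from $U'$ to the flag bundle $\mathrm{Fl}$ of $T_U$ is locally trivial with fibre $\mathbb A^\delta$. Hence $H^{n+2\delta}_c(U')\simeq H^n_c(\mathrm{Fl})(-\delta)$. Finally, $H^n_c(U)\to H^n_c(\mathrm{Fl})$ is injective by the projective bundle formula. ∎

### 4.2. Equations in a product of projective spaces

**Lemma 4.2.1.** *Let $U$ be smooth and affine of dimension $n\ge1$, with $T_U=B_1\oplus\dots\oplus B_n$ a sum of line bundles. Then $U\simeq U_f$ for a tuple $f=(f_0,\dots,f_c)$ of sections of very ample line bundles on a product $P$ of projective spaces, where $\dim P=n+c$.*

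*Proof.* *The embedding.* Put $B_{-a}=B_a^{-1}$. For $a=\pm1,\dots,\pm n$, choose sections $y_{a,0},\dots,y_{a,N_a}$ generating $B_a$, with $N_a\ge1$. Choose also a closed embedding $U\subset\mathbb A^{N_0}=\{x_0\ne0\}\subset\mathbb P^{N_0}$, with $N_0\ge2n$. Together these embed $U$ in
$$P=\mathbb P^{N_0}\times\prod_{a\neq0}\mathbb P^{N_a}$$
as a closed subscheme of $\{x_0\ne0\}$.

*The normal bundle.* Let $\mathcal N$ be the normal bundle. The normal sequence and the Euler sequences split on $U$, so
$$\mathcal N\oplus T_U\oplus\mathcal O^{2n}\simeq\mathcal O^{N_0}\oplus\bigoplus_{a\neq 0}B_a^{\oplus (N_a+1)}\simeq\mathcal M\oplus T_U\oplus\mathcal O^{2n}.$$
Here $\mathcal M$ is a direct sum of copies of $\mathcal O$ and of the $B_a$. Adding a complement of $T_U$ in a trivial bundle gives $\mathcal N\oplus\mathcal O^s\simeq\mathcal M\oplus\mathcal O^s$ for some $s$. Replacing $\mathbb A^{N_0}$ by $\mathbb A^{N_0+s}$ adds $\mathcal O^s$ to $\mathcal N$. We may thus assume that
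$$\mathcal N\simeq\bigoplus_{i=1}^cM_i|_U$$
for line bundles $M_i$ on $P$.

*An affine neighbourhood.* For $a>0$, the products $y_{a,i}y_{-a,j}$ generate $\mathcal O_U$. So $\sum p_{ij}y_{a,i}y_{-a,j}=1$ on $U$ for some polynomials $p_{ij}$ on $\mathbb A^{N_0}$. Homogenizing the left side gives a multihomogeneous form $h_a$ on $P$ that has no zero on $U$.

The form $h=x_0h_1\cdots h_n$ has positive degree in every factor, so it is a section of a very ample line bundle $L$. The open set $P^\circ=\{h\ne0\}$ is affine and contains $U$ as a closed subscheme. Let $\mathcal I$ be its ideal.

*The equations.* Since $P^\circ$ is affine, the isomorphism $\bigoplus M_i^{-1}|_U\simeq\mathcal I/\mathcal I^2$ lifts to a map $\bigoplus M_i^{-1}\to\mathcal I$. This map is given by sections $s_i\in H^0(P^\circ,M_i)$. By Nakayama's lemma they generate $\mathcal I$ near $U$. Their zero scheme is therefore a disjoint union $U\sqcup Z$ of closed subschemes.

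Choose $\varphi\in\mathcal O(P^\circ)$ equal to $1$ on $U$ and to $0$ on $Z$. For $k\gg0$, the sections $h^k\varphi$ and $h^ks_i$ extend to $P$, and the bundles $M_i\otimes L^{k}$ are very ample. Put $f_0=h\cdot h^k\varphi$ and $f_i=h^ks_i$. Then $\{f_0\neq0\}=P^\circ\cap\{\varphi\ne0\}$, and $U_f=U$ as schemes. ∎

### 4.3. Proof of Theorem 2.1.1

The case $n=0$ is clear. The twist in Lemma 4.1.1 raises centres by $2\delta$, which is exactly the increase in dimension. By that lemma and Lemma 3.1.1, we may assume that $T_U$ is a sum of line bundles.

By Lemma 4.2.1 and Proposition 3.2.3(a), $H^n_c(U)$ embeds in $H^n_c(Y\setminus D)$, where $Y$ and $D$ are smooth complete intersections in a product of projective spaces and $D$ is an ample divisor in $Y$. There is an exact sequence
$$0\to H^{n-1}(D)_{\rm van}\to H^n_c(Y\setminus D)\to H^n(Y).$$

Complete intersections of very ample divisors are connected in positive dimension, and the conjecture is trivial in dimension zero. So Theorem 1.0.1 shows that $H^n(Y)$ and $H^{n-1}(D)$ are pure of weights $n$ and $n-1$. By hard Lefschetz, $H^{n-1}(D)_{\rm van}$ is a direct summand of $H^{n-1}(D)$, so it is also pure of weight $n-1$. Lemma 3.1.1 now gives $H^n_c(Y\setminus D)\le n$, and hence $H^n_c(U)\le n$.

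For the last assertion, inertia invariants are killed by $N$. The kernel of $N$ on $S(w,r)$ has weight $w-r+1\le w$. ∎

## 5. The weak Lefschetz inequality

### 5.1. Proof of Theorem 2.2.1

The variety $U=X\setminus D$ is smooth and affine, and there is an exact sequence
$$0\to H^{n-1}(D)_{\rm van}\to H^n_c(U)\to H^n(X)_{\rm prim}\to0.\tag{5.1}$$
The weak and hard Lefschetz theorems give decompositions of Galois modules
$$H^{n-1}(D)\simeq H^{n-1}(X)\oplus H^{n-1}(D)_{\rm van},\qquad H^n(X)\simeq H^{n-2}(X)(-1)\oplus H^n(X)_{\rm prim},\tag{5.2}$$
which are orthogonal for the cup product. The outer terms of (5.1) are therefore self-dual, of weights $n-1$ and $n$. The middle term is $\le n$ by Theorem 2.1.1. Lemma 3.1.2 gives (a) and (c).

For (b), put $v=\dim H^{n-1}(D)_{\rm van}$ and $s=\sum_{i\le n-2}b_i(X)$. Centres are integers, so by (a) the primitive part contributes at most $2v$ to $\mathrm{imp}(X)$. The rest of $H^*(X)$ has dimension $2s+2b_{n-1}(X)+b_{n-2}(X)$. Since $b(D)=2s+b_{n-1}(X)+v$, we get
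$$\mathrm{imp}(X)\le2v+3s+2b_{n-1}(X)\le2b(D).\qquad ∎$$

### 5.2. A bound by Chern numbers

**Corollary 5.2.1.** *For each $n\ge1$ there is a constant $C_n$ with the following property. Let $X$ be smooth and projective of dimension $n$, and let $\mu$ be the first Chern class of an ample, base point free line bundle on $X$. Then both $\mathrm{imp}(X)$ and $\sum_{i\ne n}b_i(X)$ are at most*
$$C_n\sum_{i=1}^n\big|c_{n-i}(X)\,\mu^i\big| .$$

The point is that the term $c_n(X)=e(X)$ is absent from this sum.

*Proof.* Put $D_0=X$, and let $D_j$ be the intersection of $j$ general members of the linear system. Each $D_j$ is smooth by Bertini's theorem in characteristic zero, and $D_{n+1}=\emptyset$.

By weak Lefschetz and Poincaré duality, the Betti numbers of $D_j$ outside the middle degree add up to at most $2b(D_{j+1})$. The middle Betti number is then at most $|e(D_j)|+2b(D_{j+1})$. So $b(D_j)\le|e(D_j)|+4b(D_{j+1})$, and therefore
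$$b(D_1)\le\sum_{j=1}^n4^{j-1}|e(D_j)|,\qquad e(D_j)=\int_Xc(T_X)\Big(\frac{\mu}{1+\mu}\Big)^j .$$
For $j\ge1$, the number $e(D_j)$ is a universal linear combination of the $c_{n-i}(X)\mu^i$ with $i\ge1$. Both quantities in the statement are at most $2b(D_1)$, the first by Theorem 2.2.1(b). ∎

## 6. Applications to generic twists and hypersurface sections

### 6.1. Proof of Theorem 2.3.1

Let $L$ be very ample on $A$, and put $\lambda=c_1(a^*L)$. Consider the Cartesian square
$$\begin{array}{ccc}X_m&\xrightarrow{\ a_m\ }&A\\ \ \ \downarrow{\scriptstyle\pi_m}&&\ \ \downarrow{\scriptstyle[m]}\\ X&\xrightarrow{\ \ a\ \ }&A.\end{array}$$
Since $a_m$ is finite, $a_m^*L$ is ample and base point free. Let $\mu$ be its first Chern class. The map $[m]^*$ acts on $H^2(A)$ by $m^2$, so $\mu=m^{-2}\pi_m^*\lambda$. The cover $\pi_m$ is étale of degree $m^{2g}$. Hence
$$c_{n-i}(X_m)\,\mu^i=m^{2g-2i}\,c_{n-i}(X)\,\lambda^i .$$

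Put $C=C_n\sum_{i\ge1}|c_{n-i}(X)\lambda^i|$. Corollary 5.2.1, applied to $X_m$, gives
$$\mathrm{imp}(X_m)\le Cm^{2g-2},\qquad\sum_{i\ne n}b_i(X_m)\le Cm^{2g-2}.$$
Since $e(X_m)=m^{2g}e(X)$, the estimate for $b_n(X_m)$ follows.

Over a field where $A[m]$ is rational, the deck transformations commute with the Galois action. Thus
$$H^i(X_m)=\bigoplus_\chi H^i(X,a^*\mathcal L_\chi)$$
as Galois modules. Each $\chi$ for which purity fails in some degree contributes at least $1$ to $\mathrm{imp}(X_m)$. So there are at most $Cm^{2g-2}$ such characters. ∎

**Remark 6.1.1.** Let $X_0$ be any smooth projective variety of dimension $n$, and let $A$ be an abelian variety of the same dimension. Choose finite maps from both to $\mathbb P^n$, and move one of them by a general automorphism of $\mathbb P^n$. The fibre product $X$ is smooth [Kle74]. It is finite over $A$, and finite and surjective over $X_0$. So $H^*(X_0)$ is a direct summand of $H^*(X)$. The full conjecture is therefore equivalent to the assertion that the trivial character is never among the exceptions in Theorem 2.3.1.

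### 6.2. Proof of Theorem 2.3.2

Put $\lambda=c_1(L)$. We have
$$c_{n-i}(Y)\,\lambda^i=\int_X\frac{c(T_X)}{1+d\lambda}\cdot d\lambda\cdot\lambda^i .$$
This is a polynomial in $d$ of degree at most $n+1-i$, depending only on $(X,L)$. Corollary 5.2.1, applied to $(Y,L|_Y)$, gives $\mathrm{imp}(Y)=O(d^n)$.

It also gives $\sum_{i\neq n}b_i(Y)=O(d^n)$. Taking $i=0$ in the formula above, we find $b(Y)=\lambda^{n+1}d^{n+1}+O(d^n)$, as stated in §2.3. ∎

## 7. The error of one is the whole conjecture

We prove Theorem 2.4.1. That (a) implies (b) follows from (5.2).

Assume (b). Let $X$ be smooth and projective of dimension $n\ge1$, and let $D\subset X$ be a smooth very ample divisor. For $i<n$, the module $H^i(X)$ is a direct summand of $H^i(D)$. By induction on $n$, Poincaré duality and (5.2), it suffices to prove that $H^n(X)_{\rm prim}$ is pure.

Put $U=X\setminus D$ and write (5.1) as
$$0\to V\to E\to H\to0 .$$
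Here $E\le n$ by Theorem 2.1.1, and $V$ is pure of weight $n-1$ by (b). We study the module
$$Q=\ker(E\otimes E\to H\otimes H).$$

### 7.1. A bound on $Q$

By Artin vanishing and the Künneth formula, $E\otimes E=H^{2n}_c(U\times U)$. Since $H\otimes H$ injects into $H^{2n}(X\times X)$, we have
$$Q=\ker\big(H^{2n}_c(U\times U)\to H^{2n}(X\times X)\big).$$
The variety $U\times U$ is the complement of the very ample divisor $(D\times X)+(X\times D)$. By Proposition 3.2.3(b), $Q$ embeds in $H^{2n-1}(Z)_{\rm van}$ for a smooth very ample divisor $Z\subset X\times X$. Hypothesis (b) and Lemma 3.1.1 give
$$Q\le2n-1.\tag{7.1}$$

### 7.2. An impure string violates the bound

We now pass to graded $N$-modules. Suppose that $H$ is not pure. By self-duality it contains a string $S(n+\varepsilon,r)$ with $\varepsilon\ge1$. Put $T=S(0,r+\varepsilon-1)$. By (3.1), tensoring with $T$ does not change centres, and $H\otimes T$ contains $S(n+\varepsilon,\varepsilon)$. The bottom vector $v$ of this string has degree $n+1$ and satisfies $Nv=0$.

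Lift $v$ to an element $y\in E\otimes T$ of degree $n+1$, and put $\xi=Ny$. Then $\xi$ lies in $V\otimes T$ and has degree $n-1$. Since $V\otimes T$ is pure of weight $n-1$, the map
$$N^2:(V\otimes T)_{n+1}\to(V\otimes T)_{n-3}$$
is bijective. After changing $y$ by an element of $V\otimes T$, we may therefore assume that $N\xi=0$.

We have $\xi\ne0$. Otherwise $y$ would span a submodule of $E\otimes T$ with centre $n+1$, which is impossible because $E\otimes T\le n$. Consider
$$\omega=y\otimes\xi-\xi\otimes y .$$
It is nonzero, because $y$ and $\xi$ are nonzero of different degrees. It lies in $Q\otimes T\otimes T$, because $\xi$ maps to zero in $H\otimes T$. It has degree $2n$, and
$$N\omega=\xi\otimes\xi-\xi\otimes\xi=0 .$$
So $\omega$ spans a submodule of centre $2n$. But $Q\otimes T\otimes T\le2n-1$ by (7.1) and (3.1), which contradicts Lemma 3.1.1. Hence $H$ is pure of weight $n$. ∎
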